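\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{Two-sided moment and tail estimates for Banach space valued chaoses of every order}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper determines, up to constants, the moments and tails of a chaos of any order with coefficients in any Banach space. The underlying variables are independent and centered, and their moments satisfy a doubling condition. The constants depend only on the order and on the doubling constant. For Gaussian variables the result proves a conjecture of Adamczak, Lata\l a and Meller, which was open already for order two. For real coefficients it extends to all orders the estimate that Adamczak and Lata\l a proved up to order three for variables with log-concave tails, a case that includes random signs. The proof replaces covering arguments with a non-asymptotic large deviations bound that is uniform over the frozen variables and over an equicontinuous family of test functions.
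\end{abstract}

\section{Introduction}

A chaos is a multilinear form evaluated at independent random vectors. Let $(\cE,\|\cdot\|)$ be a real Banach space and let $X^1,\dots,X^d$ be independent random vectors in $\R^n$ with independent centered coordinates. The chaos of order $d$ with coefficients $a_{i_1\dots i_d}\in\cE$ is
\begin{equation}\label{eq:S}
 S=\sum_{i_1,\dots,i_d=1}^n a_{i_1\dots i_d}X^1_{i_1}\cdots X^d_{i_d}.
\end{equation}
Bounds on the moments $\|S\|_p=(\E\|S\|^p)^{1/p}$ go back to Khintchine and to Hanson and Wright \cite{hw}. They underlie exponential inequalities for $U$-statistics \cite{ad}, concentration of non-Lipschitz functions \cite{aw}, and restricted isometry estimates \cite{kmr}. The basic problem is to find a formula that gives $\|S\|_p$ up to a factor independent of $p$, $n$, the coefficients and the space. We write $\asymp$ for such a two-sided estimate.

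For $d=1$ the answer is
\begin{equation}\label{eq:linear}
 \|S\|_p\asymp \E\|S\|+\sup_{\varphi\in\cE^*,\ \|\varphi\|\le1}\|\varphi(S)\|_p.
\end{equation}
This was proved for random signs by Dilworth and Montgomery-Smith \cite{dms} and for symmetric variables with log-concave tails by Lata\l a \cite{l96}. Lata\l a and Strzelecka \cite{ls} proved it whenever the coordinates satisfy $\|X\|_{2q}\le\alpha\|X\|_q$ for all $q\ge2$. They also showed that this condition is necessary for identically distributed coordinates.

To see what changes in higher order, consider the Gaussian chaos $S=\sum a_{ij}g_ig_j'$ with $a_{ij}=a_{ji}$. The estimates of Borell \cite{bo} and of Arcones and Gin\'e \cite{ag} are two-sided, but they contain the term $\sqrt p\,\E\sup_{|x|\le1}\|\sum a_{ij}x_ig_j\|$. This expected supremum is the main obstacle to using them. Adamczak, Lata\l a and Meller \cite{alm1} conjectured that the supremum can be moved outside the expectation, at the price of one deterministic term:
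\begin{align}\label{eq:alm}
 \|S\|_p\asymp{}&\E\|S\|+\sqrt p\sup_{|x|\le1}\E\Big\|\sum a_{ij}x_ig_j\Big\|\nonumber\\
 &+\sqrt p\sup_{\sum T_{ij}^2\le1}\Big\|\sum a_{ij}T_{ij}\Big\|
 +p\sup_{|x|,|y|\le1}\Big\|\sum a_{ij}x_iy_j\Big\|.
\end{align}
They proved the lower bound. They proved the upper bound either with a loss logarithmic in $p$, or with an additional term $\E\|\sum a_{ij}g_{ij}\|$, where the $g_{ij}$ are independent Gaussians. In \cite{alm2} they stated the conjecture for every order and proved it for a class of spaces that includes $L_q$, with constants depending on the space. Meller \cite{m22} obtained partial results of order two for $L_q$-valued chaoses in variables with log-concave tails.

For non-Gaussian variables there has been a gap even when $\cE=\R$. For log-concave tails, explicit two-sided estimates are due to Gluskin and Kwapie\'n \cite{gk} for $d=1$, to Lata\l a \cite{l99} for $d=2$, and to Adamczak and Lata\l a \cite{al} for $d=3$. The last paper proves a lower bound for every $d$ and leaves open whether it can be reversed for $d\ge4$. Random signs are the basic open case. Under the doubling condition, Meller \cite{m19} treated $d=2$. All orders are known for Gaussian variables \cite{l06}, exponential variables \cite{al}, and variables with log-convex tails \cite{kl}.

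Theorem \ref{thm:main} settles both problems. It gives one formula for every order and every Banach space, under the same doubling condition that is needed for \eqref{eq:linear}. We know of no earlier solution of either problem.

The upper bounds in \cite{l06,al,alm1,alm2} rely on covering numbers, which are a quantitative form of compactness. Our approach has a parallel in the work of Salins \cite{sa} on large deviations that are uniform over an index set. He showed that compactness is not needed if each index is compared with its own level set, as in the formulation of Freidlin and Wentzell. This formulation is equivalent to a Laplace principle in which every member of an equicontinuous family of test functions is compared with its own variational value. He verifies that principle by estimates that are uniform over all controls of bounded energy.

Our argument resembles a non-asymptotic version of this scheme, with $p$ in the role of the speed. The index is the frozen value $y$ of all the random vectors but one. The test functions are the linear functionals of norm at most one. Lemma \ref{lem:uniform} shows that a single random factor compares every test function with its own variational value, and that this factor has moments bounded uniformly in $y$. Because one factor serves all test functions, the test function may be chosen after the remaining vector has been seen. Because the bound is uniform in $y$, we may then integrate over $y$ instead of discretizing it. This reduces the Banach space problem to the real one. The real problem for random signs is solved in the same way, by an estimate that is uniform over controls of bounded energy (Lemma \ref{lem:control}).

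Two ideas are borrowed. Adding Gaussian noise to a control is the PAC-Bayesian device with which Aden-Ali \cite{aa} reproved Lata\l a's theorem on real Gaussian chaoses. Replacing a variable by a product of variables with lighter tails is a device used in \cite{al,m19}. Here the factors are sums of random signs, and Lemma \ref{lem:overlap} removes the repeated indices that they create.

Section \ref{S:results} contains the assumptions and the main results. Section \ref{S:counter} shows by counterexamples that the formula needs its intermediate terms and its moment assumption. Section \ref{S:example} derives a Hanson--Wright inequality in arbitrary Banach spaces. Section \ref{S:reduction} reduces the problem to real chaoses, Sections \ref{S:signs} and \ref{S:general} treat real chaoses, and Section \ref{S:main} combines the two parts. Appendix \ref{S:appendix} collects the facts about sums of independent variables that we use.

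\section{Assumptions and main results}\label{S:results}

Let $[d]=\{1,\dots,d\}$. For $J\subset[d]$, let $\cH_J$ be the space of real arrays indexed by $\bi_J=(i_j)_{j\in J}\in[n]^J$, with $\cH_\emptyset=\R$. It carries the Euclidean inner product $\ip{\cdot}{\cdot}$ and norm $|\cdot|$. For disjoint $J,J'$, the tensor product of $T\in\cH_J$ and $T'\in\cH_{J'}$ is $T\otimes T'\in\cH_{J\cup J'}$. For $s\in J$ and $i\in[n]$, the slice $T_{s:i}\in\cH_{J\setminus\{s\}}$ is obtained from $T$ by fixing $i_s=i$.

Set $X^J=\bigotimes_{j\in J}X^j$ and $X^\emptyset=1$. Define $A:\cH_{[d]}\to\cE$ by $A(T)=\sum_{\bi}a_\bi T(\bi)$, so that $S=A(X^{[d]})$.

\begin{assumption}\label{as:reg}
The variables $X^j_i$, $j\in[d]$, $i\in[n]$, are independent, with mean zero and variance one. There is $\alpha\ge1$ such that $\|X^j_i\|_{2q}\le\alpha\|X^j_i\|_q$ for all $i,j$ and all $q\ge2$.
\end{assumption}

The next definition describes the values that $X^j$ can be pushed to at total cost $p$.

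\begin{definition}\label{def:K}
Let $t^j_i(q)=\min\{\sqrt q,1\}$ for $0\le q\le2$ and $t^j_i(q)=\|X^j_i\|_q$ for $q\ge2$. Define
\[
 K_j(p)=\Big\{x\in\R^n:\ |x_i|\le t^j_i(q_i)\text{ for some }q_i\ge0\text{ with }\sum_iq_i\le p\Big\}.
\]
\end{definition}

\begin{definition}[Controls]\label{def:control}
A rooted partition of $J\subset[d]$ is a partition $\pi$ of $J$ into nonempty blocks, together with a root $s(B)\in B$ for each block $B$. A control of level $p$ on $J$ is an array $\bigotimes_{B\in\pi}T^B$, where $\pi$ is a rooted partition of $J$ and each $T^B\in\cH_B$ satisfies
\begin{equation}\label{eq:control}
 \big(|T^B_{s(B):i}|\big)_{i\in[n]}\in K_{s(B)}(p).
\end{equation}
The set of these controls is $\cC_J(p)$. We put $\cC_\emptyset(p)=\{1\}$.
\end{definition}

Replace some of the random vectors by a deterministic control, average over the others, and take the largest result:
\begin{equation}\label{eq:Lambda}
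 \Lambda(p)=\max_{J\subset[d]}\ \sup_{T\in\cC_J(p)}\E\big\|A\big(T\otimes X^{[d]\setminus J}\big)\big\|.
\end{equation}

\begin{theorem}\label{thm:main}
Under Assumption \ref{as:reg}, there is $C=C(d,\alpha)$ such that for every Banach space $\cE$, all coefficients and all $p\ge2$,
\begin{equation}\label{eq:main}
 C^{-1}\Lambda(p)\le\|S\|_p\le C\Lambda(p).
\end{equation}
Furthermore,
\begin{equation}\label{eq:tails}
 \Pro\big(\|S\|>C\Lambda(p)\big)\le e^{-p},\qquad
 \Pro\big(\|S\|\ge C^{-1}\Lambda(p)\big)\ge\min\{C^{-1},e^{-p}\}.
\end{equation}
\end{theorem}

In Section \ref{S:main} we deduce this from the next two theorems. The first says that for real coefficients only the deterministic term $J=[d]$ is needed.

\begin{theorem}\label{thm:real}
Under Assumption \ref{as:reg}, there is $C=C(d,\alpha)$ such that for all $M\in\cH_{[d]}$ and $p\ge2$,
\[
 C^{-1}\sup_{T\in\cC_{[d]}(p)}\ip MT\le\|\ip M{X^{[d]}}\|_p\le C\sup_{T\in\cC_{[d]}(p)}\ip MT.
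\]
\end{theorem}

The proof occupies Sections \ref{S:signs} and \ref{S:general}.
\vspace{.3cm}

The second theorem does not require the coordinates of $X^j$ to be independent.

\begin{assumption}\label{as:ws}
The vectors $X^1,\dots,X^d$ are independent and have finite moments of all orders. There is $\beta\ge1$ such that the following hold for all $j\in[d]$ and $p\ge2$.
\begin{enumerate}[(a)]
\item For every nonempty bounded $V\subset\R^n$,
\[
 \Big\|\sup_{v\in V}|\ip v{X^j}|\Big\|_p\le\beta\Big(\E\sup_{v\in V}|\ip v{X^j}|+\sup_{v\in V}\|\ip v{X^j}\|_p\Big).
\]
\item For every $v\in\R^n$, $\|\ip v{X^j}\|_{2p}\le\beta\|\ip v{X^j}\|_p$.
\end{enumerate}
\end{assumption}

The role of the level sets of a rate function is played by the $L_p$-centroid bodies
\begin{equation}\label{eq:Phi}
 \Phi_J(p)=\big\{T\in\cH_J:\ |\ip MT|\le\|\ip M{X^J}\|_p\text{ for all }M\in\cH_J\big\}.
\end{equation}
The set $\Phi_J(p)$ is compact, convex and symmetric, and its support function is $M\mapsto\|\ip M{X^J}\|_p$. We write $\Phi_j$ for $\Phi_{\{j\}}$.

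\begin{theorem}\label{thm:reduction}
Under Assumption \ref{as:ws}, there is $C=C(d,\beta)$ such that for every Banach space $\cE$, all coefficients and all $p\ge2$, the quantity
\[
 \sigma(p)=\max_{J\subset[d]}\ \sup_{T\in\Phi_J(p)}\E\big\|A\big(T\otimes X^{[d]\setminus J}\big)\big\|
\]
satisfies $\sigma(p)\le\|S\|_p\le C\sigma(p)$.
\end{theorem}

The proof occupies Section \ref{S:reduction}.

\begin{remark}[The two open problems]\label{rem:cases}
The set $K_j(p)$ may be replaced by any set $K$ that is invariant under sign changes of coordinates and whose support function $h_K$ is comparable to $v\mapsto\|\ip v{X^j}\|_p$. To see this, note that $K_j(p)$ is such a set, by Theorem \ref{thm:real} with $d=1$. The arrays whose slice norms lie in $K$ form a set with support function $M\mapsto h_K((|M_{j:i}|)_i)$. Different choices of $K$ therefore give comparable closed convex hulls, and the expectation in \eqref{eq:Lambda} is a seminorm in each $T^B$.

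For standard Gaussian vectors $g^j$ we may take the Euclidean ball of radius $\sqrt p$. The roots become irrelevant and, with constants depending only on $d$,
\begin{equation}\label{eq:gauss}
 \|S\|_p\asymp\sum_{J\subset[d]}\ \sum_{\pi\text{ partition of }J}p^{|\pi|/2}\sup_{|T^B|\le1}
 \E\Big\|\sum_\bi a_\bi\prod_{B\in\pi}T^B(\bi_B)\prod_{j\notin J}g^j_{i_j}\Big\|.
\end{equation}
This is the conjecture of \cite{alm2}, and it contains \eqref{eq:alm}.

Next, let the variables be symmetric with $N^j_i(t)=-\log\Pro(|X^j_i|\ge t)$ convex, normalized by $\inf\{t:N^j_i(t)\ge1\}=1$. The doubling condition holds with a universal $\alpha$. The variances lie between two universal positive constants, so by the contraction principle the change of normalization affects only the constants. By \cite{gk} we may take $K=\{x:\sum_i\hat N^j_i(|x_i|)\le p\}$, where $\hat N^j_i(t)$ equals $t^2$ for $t\le1$ and $N^j_i(t)$ for $t>1$. Theorem \ref{thm:real} is then the estimate of \cite{al} for every $d$.
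\end{remark}

\begin{remark}
Let $P$ be an $\cE$-valued multilinear polynomial of degree $d$ in a single sequence of independent symmetric variables. By Kwapie\'n's decoupling inequalities \cite{kw}, $\|P\|_p$ is comparable to the sum of the $L_p$ norms of its decoupled homogeneous parts, written with symmetric coefficients. The constants depend only on $d$. Theorem \ref{thm:main} therefore applies to such polynomials, and in particular to every function of degree $d$ from $\{-1,1\}^n$ to $\cE$.
\end{remark}

\section{Counterexamples}\label{S:counter}

The terms $J=\emptyset$ and $J=[d]$ of \eqref{eq:Lambda} correspond to the two terms of \eqref{eq:linear}. An elementary example shows that they do not suffice.

\begin{theorem}
The estimate \eqref{eq:linear} fails for chaoses of order two in random signs.
\end{theorem}

\begin{proof}
Let $p\ge2$ be an integer, $n=p^2$ and $\cE=\ell_1^n$. Take $S=(X^1_1+\dots+X^1_p)X^2$. With probability at least $2^{-p}$ we have $\|S\|=np$, so $\|S\|_p\ge p^3/2$. On the other hand, $\E\|S\|\le n\sqrt p=p^{5/2}$. For $\|\varphi\|\le1$, Khintchine's inequality gives $\|\varphi(S)\|_p\le p\sqrt{pn}=p^{5/2}$.
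\end{proof}

Let $\Lambda^*(p)$ be defined as in \eqref{eq:Lambda}, with $\Phi_j(p)$ in place of $K_j(p)$. For real chaoses of order one in symmetric variables, $\Lambda^*(p)=\|S\|_p$ without any doubling condition. This does not persist in order two.

\begin{theorem}
There is no universal $C$ such that $\|S\|_p\le C\Lambda^*(p)$ for all real chaoses of order two in independent symmetric variables of variance one.
\end{theorem}

\begin{proof}
Fix an even $p\ge4$. Let $\delta^{-1}$ be an integer and $n=\delta^{-2}$. Let each $X^j_i$ take the values $\pm\delta^{-1/2}$ with probability $\delta/2$ each, and vanish otherwise. Put $S=\sum_iX^1_iX^2_i$. As $\delta\to0$, $\delta S$ converges in law to a sum of a Poisson$(1)$ number of random signs. This sum equals $k$ with probability at least $e^{-1}2^{-k}/k!$. Taking $k=\lfloor p/\log p\rfloor$ gives
\[
 \liminf_{\delta\to0}\delta\|S\|_p\ge c\,p/\log p
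\]
with a universal $c>0$.

By the Khintchine and Minkowski inequalities, $\Phi_j(p)$ lies in the ball of radius $R=\sqrt p\,\delta^{1/p-1/2}$. The terms of $\Lambda^*(p)$ with $J\neq\emptyset$ and only singleton blocks are at most $\max\{R,R^2\}=o(\delta^{-1})$. The term $J=\emptyset$ is at most $\delta^{-1}$. The terms with the block $\{1,2\}$ are at most $\|\sum_iX^1_i\|_p$. The variable $\delta\sum_iX_i^1$ has variance one, and its cumulants of order $k\ge3$ are $O(\delta^{k/2-1})$. Its moments therefore converge to the Gaussian moments, and $\limsup_{\delta\to0}\delta\Lambda^*(p)\le\sqrt p$. Now let $p\to\infty$.
\end{proof}

\begin{remark}
The additional term $\E\|\sum a_{ij}g_{ij}\|$ in the upper bound of \cite{alm1} can be much larger than the moment it bounds. Take $\cE$ to be the $n\times n$ matrices with the trace norm and $a_{ij}=e_ie_j^{\mathsf T}+e_je_i^{\mathsf T}$. Then $\|S\|_2\le2n$, while $\E\|\sum a_{ij}g_{ij}\|$ is of order $n^{3/2}$.
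\end{remark}

\section{Example - quadratic forms with vector coefficients}\label{S:example}

Let $(a_{ij})$ be a symmetric $\cE$-valued matrix with zero diagonal. Let $g,g'$ be independent standard Gaussian vectors and set
\begin{gather*}
 m=\E\Big\|\sum a_{ij}g_ig'_j\Big\|,\qquad V=\sup_{|x|,|y|\le1}\Big\|\sum a_{ij}x_iy_j\Big\|,\\
 U=\sup_{|x|\le1}\E\Big\|\sum a_{ij}x_ig_j\Big\|+\sup_{|T|\le1}\Big\|\sum a_{ij}T_{ij}\Big\|.
\end{gather*}
The following Hanson--Wright inequality holds with no condition on $\cE$, and without the additional term of \cite{alm1}.

\begin{theorem}
Let $\xi_1,\dots,\xi_n$ be independent and centered, with $\Pro(|\xi_i|>t)\le2e^{-t^2/2}$ for all $t>0$. There is a universal $C$ such that for all $p\ge2$,
\[
 \Pro\Big(\Big\|\sum a_{ij}\xi_i\xi_j\Big\|>C\big(m+\sqrt p\,U+pV\big)\Big)\le e^{-p}.
\]
\end{theorem}

\begin{proof}
Let $\xi'$ be an independent copy of $\xi$. By decoupling \cite[Theorem 3.1.1]{dg}, $\|\sum a_{ij}\xi_i\xi_j\|_p\le C\|\sum a_{ij}\xi_i\xi'_j\|_p$. We also have $\Pro(|\xi_i|>t)\le C\Pro(2|g_i|>t)$. Apply (A1) and (A2) of Appendix \ref{S:appendix} first to $\xi$ and then to $\xi'$. This bounds the last norm by $C\|\sum a_{ij}g_ig'_j\|_p$. The result follows from \eqref{eq:gauss} and Markov's inequality.
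\end{proof}

\section{Uniformity over test functions -- Proof of Theorem \ref{thm:reduction}}\label{S:reduction}

Assumption \ref{as:ws} is in force in this section, and $C$ denotes a constant depending only on $d$ and $\beta$.

Let $D\subset[d]$ and let $N$ be a seminorm on $\cH_D$. Our test functions are the linear functions that are $1$-Lipschitz for $N$,
\[
 L(N)=\{M\in\cH_D:\ |\ip MT|\le N(T)\text{ for all }T\in\cH_D\}.
\]
By the Hahn--Banach theorem, $N(T)=\sup_{M\in L(N)}\ip MT$. For $J\subset D$, define a seminorm on $\cH_J$ by
\[
 N_J(T)=\E N(T\otimes X^{D\setminus J}).
\]
Then $(N_J)_{J'}=N_{J'}$ for $J'\subset J$. Finally, set
\begin{equation}\label{eq:sigma}
 \sigma_J(N,p)=\sup_{T\in\Phi_J(p)}N_J(T)=\sup_{M\in L(N_J)}\|\ip M{X^J}\|_p.
\end{equation}

\begin{lemma}\label{lem:double}
For every seminorm $N$ on $\cH_D$, every $J\subset D$ and every $p\ge2$,
\[
 \|N(X^D)\|_{2p}\le C\|N(X^D)\|_p,\qquad \sigma_J(N,2p)\le C\sigma_J(N,p).
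\]
\end{lemma}

\begin{proof}
If $D=\{j\}$, Assumption \ref{as:ws} with $V=L(N)$ gives the first inequality with constant $\beta(1+\beta)$. In general, apply this case to one vector $X^j$, conditionally on the others. The map $T\mapsto\|N(T\otimes X^j)\|_p$ is a seminorm on $\cH_{D\setminus\{j\}}$, so the first inequality follows by induction on $|D|$. Applying it to the seminorms $|\ip M\cdot|$ in \eqref{eq:sigma} gives the second.
\end{proof}

In the next two lemmas, $j\notin J$ and $N$ is a seminorm on $\cH_{J\cup\{j\}}$. Fix $q\ge2$. For an index $y\in\cH_J$ and a test function $M\in L(N)$, define the variational value
\[
 w(y,M)=\sup_{u\in\Phi_j(q)}\ip M{y\otimes u}=\|\ip M{y\otimes X^j}\|_q.
\]
For $z\in\R^n$, let
\begin{equation}\label{eq:Theta}
 \Theta(y,z)=\sup_{M\in L(N)}\frac{|\ip M{y\otimes z}|}{N_J(y)+w(y,M)},
\end{equation}
with $\Theta(y,z)=0$ when $N_J(y)=0$. The supremum may be restricted to a countable dense subset of $L(N)$, so $\Theta$ is jointly measurable.

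\begin{lemma}\label{lem:uniform}
We have $\sup_{y\in\cH_J}\|\Theta(y,X^j)\|_q\le2\beta$.
\end{lemma}

\begin{proof}
Fix $y$ with $N_J(y)>0$. Apply Assumption \ref{as:ws}(a) to the bounded family of linear forms
\[
 z\mapsto\frac{\ip M{y\otimes z}}{N_J(y)+w(y,M)},\qquad M\in L(N).
\]
The expected supremum is at most $\E N(y\otimes X^j)/N_J(y)=1$. Each form has $L_q$ norm at most $1$, by the definition of $w$.
\end{proof}

\begin{remark}
Lemma \ref{lem:uniform} is an upper bound of Freidlin--Wentzell type. Let $\Psi_y=\{y\otimes u:u\in\Phi_j(q)\}$ and $\theta=2e\beta$. The $N$-distance from $y\otimes z$ to $\theta\Psi_y$ equals $\sup_{M\in L(N)}(\ip M{y\otimes z}-\theta w(y,M))$. Markov's inequality then gives
\[
 \sup_{y\in\cH_J}\Pro\big(\mathrm{dist}_N(y\otimes X^j,\theta\Psi_y)>\theta N_J(y)\big)\le e^{-q}.
\]
As in \cite{sa}, the order of operations matters. Each test function is compared with its own value before the supremum is taken. If $w(y,M)$ were replaced by $\sup_Mw(y,M)$, the next proof would produce another expected supremum.
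\end{remark}

\begin{lemma}\label{lem:exchange}
For every $p\ge2$,
\[
 \Big\|\sup_{T\in\Phi_J(p)}N(T\otimes X^j)\Big\|_p\le2\beta\Big(\|N_J(X^J)\|_{2p}+\sigma_{J\cup\{j\}}(N,2p)\Big).
\]
\end{lemma}

\begin{proof}
Take $q=2p$ in \eqref{eq:Theta} and write $Y=X^J$. If $N_J(y)=0$, then $N(y\otimes X^j)=0$ almost surely. Hence, for almost every $(y,z)$ under the law of $(Y,X^j)$,
\[
 |\ip M{y\otimes z}|\le\Theta(y,z)\big(N_J(y)+w(y,M)\big)\quad\text{for all }M\in L(N).
\]
By Fubini's theorem and the Cauchy--Schwarz inequality, for almost every $z$ and all $M\in L(N)$,
\begin{equation}\label{eq:CS}
 \|\ip M{Y\otimes z}\|_p\le\|\Theta(Y,z)\|_{2p}\big(\|N_J(Y)\|_{2p}+\|w(Y,M)\|_{2p}\big).
\end{equation}
Since $Y$ and $X^j$ are independent,
\[
 \|w(Y,M)\|_{2p}=\|\ip M{Y\otimes X^j}\|_{2p}\le\sigma_{J\cup\{j\}}(N,2p).
\]
The supremum over $M\in L(N)$ of the left side of \eqref{eq:CS} equals $\sup_{T\in\Phi_J(p)}N(T\otimes z)$. It remains to take the $L_p$ norm in $z$. The function $z\mapsto\|\Theta(Y,z)\|_{2p}$ has $L_p$ norm at most $\|\Theta(Y,X^j)\|_{2p}$. This is at most $2\beta$, by Lemma \ref{lem:uniform} applied conditionally on $Y$.
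\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:reduction}]
We show that for every $D\subset[d]$ and every seminorm $N$ on $\cH_D$,
\begin{equation}\label{eq:induct}
 \max_{J\subset D}\sigma_J(N,p)\le\|N(X^D)\|_p\le C\max_{J\subset D}\sigma_J(N,p).
\end{equation}
The theorem is the case $D=[d]$, $N(T)=\|A(T)\|$. The lower bound holds because $\sigma_J(N,p)\le\|N_J(X^J)\|_p\le\|N(X^D)\|_p$, by \eqref{eq:sigma} and Jensen's inequality.

The upper bound is proved by induction on $|D|$. It is trivial for $D=\emptyset$. Otherwise fix $j\in D$ and let $D'=D\setminus\{j\}$. For each $z\in\R^n$, the induction hypothesis for the seminorm $T\mapsto N(T\otimes z)$ gives
\[
 \|N(X^{D'}\otimes z)\|_p\le C\sum_{J\subset D'}\ \sup_{T\in\Phi_J(p)}N_{J\cup\{j\}}(T\otimes z).
\]
Set $z=X^j$ and take $L_p$ norms. Apply Lemma \ref{lem:exchange} to each seminorm $N_{J\cup\{j\}}$, and then Lemma \ref{lem:double}. This yields
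\[
 \|N(X^D)\|_p\le C\sum_{J\subset D'}\Big(\|N_J(X^J)\|_p+\sigma_{J\cup\{j\}}(N,p)\Big).
\]
Since $|J|<|D|$, the induction hypothesis bounds $\|N_J(X^J)\|_p$ by $C\max_{J'\subset J}\sigma_{J'}(N,p)$. This proves \eqref{eq:induct}.
\end{proof}

\section{Uniformity over controls -- The upper bound for random signs}\label{S:signs}

In this section $\e,\e^1,\dots,\e^d$ are independent vectors of independent uniform signs. For $q\ge0$, let
\begin{equation}\label{eq:rho}
 \rho_q(v)=\sup\{\ip vx:\ |x|_\infty\le1,\ |x|^2\le q\}=\inf_{v=v'+v''}\big(|v'|_1+\sqrt q\,|v''|\big).
\end{equation}
Here $|\cdot|_1$ and $|\cdot|_\infty$ are the $\ell_1$ and $\ell_\infty$ norms. For signs, the constraint \eqref{eq:control} reads
\begin{equation}\label{eq:signcontrol}
 |T^B|^2\le p,\qquad \max_i|T^B_{s(B):i}|\le1.
\end{equation}

\begin{lemma}\label{lem:control}
Let $H_1,\dots,H_k$ be Euclidean spaces and let $v:H_1\times\dots\times H_k\to\R^n$ be multilinear. Let $\Gamma=(\Gamma^1,\dots,\Gamma^k)$ be a standard Gaussian vector in the product space. Let $p\ge2$ and let $\mathcal U$ be a set of points $T=(T^1,\dots,T^k)$ with $|T^l|^2\le p$ for all $l$. Then
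\[
 \Big\|\sup_{T\in\mathcal U}|\ip{v(T)}\e|\Big\|_p\le2e^k\sup_{T\in\mathcal U}\|\rho_p(v(\Gamma+T))\|_2.
\]
\end{lemma}

\begin{proof}
Let $\Theta(y,z)=|\ip{v(y)}z|/\rho_p(v(y))$, with $\Theta(y,z)=0$ if $v(y)=0$. By (A3) and the inequality $\rho_{4p}\le2\rho_p$,
\begin{equation}\label{eq:unif2}
 \sup_y\|\Theta(y,\e)\|_{4p}\le2.
\end{equation}
Fix $z\in\R^n$ and $T\in\mathcal U$. Multilinearity gives $v(T)=\E v(\Gamma+T)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:skeleton}
 |\ip{v(T)}z|\le\|\Theta(\Gamma+T,z)\|_2\,\|\rho_p(v(\Gamma+T))\|_2.
\end{equation}
The law of $\Gamma+T$ has density $\exp(\ip T\Gamma-|T|^2/2)$ with respect to the law of $\Gamma$. The $L_{2p/(2p-1)}$ norm of this density is $\exp(|T|^2/(4p-2))$, which is at most $e^{k}$ because $|T|^2\le kp$. H\"older's inequality gives
\[
 \|\Theta(\Gamma+T,z)\|_2\le e^k\|\Theta(\Gamma,z)\|_{4p}.
\]
The right side does not depend on $T$. By \eqref{eq:unif2} and Fubini's theorem, its $L_p$ norm in $z=\e$ is at most $2e^k$. The lemma follows by taking the supremum over $T$ in \eqref{eq:skeleton}.
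\end{proof}

\begin{lemma}\label{lem:signs}
There is $C=C(d)$ such that for all $M\in\cH_{[d]}$ and $p\ge2$,
\[
 \|\ip M{\e^1\otimes\dots\otimes\e^d}\|_p\le C\sup\Big\langle M,\bigotimes_{B\in\pi}T^B\Big\rangle.
\]
The supremum is over rooted partitions $\pi$ of $[d]$ and arrays satisfying \eqref{eq:signcontrol}.
\end{lemma}

\begin{proof}
Call the supremum $R$. We use induction on $d$. The case $d=1$ is (A3).

Let $d\ge2$. For a rooted partition $\pi=\{B_1,\dots,B_k\}$ of $[d-1]$, let $\mathcal U_\pi$ be the set of $(T^1,\dots,T^k)\in\prod_l\cH_{B_l}$ satisfying \eqref{eq:signcontrol}. Define
\[
 v_\pi(y^1,\dots,y^k)=\big(\ip{M_{d:i}}{y^1\otimes\dots\otimes y^k}\big)_{i\in[n]}.
\]
Apply the induction hypothesis conditionally on $\e^d$, and then Lemma \ref{lem:control}. We obtain
\begin{align}\label{eq:signstep}
 \|\ip M{\e^1\otimes\dots\otimes\e^d}\|_p
 &\le C\sum_\pi\Big\|\sup_{T\in\mathcal U_\pi}|\ip{v_\pi(T)}{\e^d}|\Big\|_p\nonumber\\
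 &\le C\sum_\pi\sup_{T\in\mathcal U_\pi}\|\rho_p(v_\pi(\Gamma+T))\|_2.
\end{align}

Fix $\pi$ and $T$. Expand $v_\pi(\Gamma+T)=\sum_{I\subset[k]}V^I$, where $V^I$ has argument $\Gamma^l$ for $l\in I$ and $T^l$ for $l\notin I$. It suffices to prove that $\|\rho_p(V^I)\|_2\le R$ for each $I$.

Let $B=\{d\}\cup\bigcup_{l\in I}B_l$. Define $W\in\cH_B$ by
\[
 \ip WF=\Big\langle M,F\otimes\bigotimes_{l\notin I}T^l\Big\rangle,\qquad F\in\cH_B.
\]
Then $V^I_i=\ip{W_{d:i}}{\bigotimes_{l\in I}\Gamma^l}$, so $\omega_i:=\|V^I_i\|_2=|W_{d:i}|$. Write $V^I_i=\omega_i\xi_i$ with $\|\xi_i\|_2\le1$. For any decomposition $\omega=\omega'+\omega''$,
\[
 \|\rho_p(V^I)\|_2\le\Big\|\sum_i|\omega'_i\xi_i|\Big\|_2+\sqrt p\,\Big(\E\sum_i(\omega_i''\xi_i)^2\Big)^{1/2}\le|\omega'|_1+\sqrt p\,|\omega''|.
\]
Therefore $\|\rho_p(V^I)\|_2\le\rho_p(\omega)=\sum_ix_i|W_{d:i}|$ for some $x\in[0,1]^n$ with $|x|^2\le p$.

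Let $F\in\cH_B$ have slices $F_{d:i}=x_iW_{d:i}/|W_{d:i}|$, taken to be zero when $W_{d:i}=0$. Then $F$ satisfies \eqref{eq:signcontrol} with root $d$. The block $B$ and the blocks $B_l$, $l\notin I$, form a rooted partition of $[d]$. Hence $\rho_p(\omega)=\ip WF\le R$.
\end{proof}

\section{General variables -- Proof of Theorem \ref{thm:real}}\label{S:general}

Assumption \ref{as:reg} is in force in this section, and $C$ depends only on $d$ and $\alpha$. Multiplying the variables by independent signs leaves $K_j(p)$ unchanged. By (A1), it changes $\|\ip M{X^{[d]}}\|_p$ by a factor of at most $2^d$. We may therefore assume that all variables are symmetric.

\begin{lemma}\label{lem:lower}
For $p\ge2$, $\cC_{[d]}(p)\subset C\Phi_{[d]}(p)$.
\end{lemma}

\begin{proof}
Let $T\in\cH_B$ satisfy \eqref{eq:control} with root $s$, and let $M\in\cH_B$. Put $V_i=\ip{M_{s:i}}{X^{B\setminus\{s\}}}$. By symmetry, $\ip M{X^B}=\sum_iX^s_iV_i$ has the same law as $\sum_iX^s_i|V_i|$. Use Lemma \ref{lem:K}(ii), then Lemma \ref{lem:K}(iii) with the contraction principle, and then Jensen's inequality:
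\[
 |\ip MT|\le\sum_i|M_{s:i}||T_{s:i}|\le C\Big\|\sum_iX^s_i|M_{s:i}|\Big\|_p\le C\Big\|\sum_iX_i^s\,\E|V_i|\Big\|_p\le C\|\ip M{X^B}\|_p.
\]
Thus $T\in C\Phi_B(p)$.

If $B,B'$ are disjoint, $T\in\Phi_B(p)$ and $T'\in\Phi_{B'}(p)$, then for every $M\in\cH_{B\cup B'}$,
\[
 |\ip M{T\otimes T'}|^p\le\E|\ip M{X^B\otimes T'}|^p\le\E|\ip M{X^B\otimes X^{B'}}|^p.
\]
Hence $T\otimes T'\in\Phi_{B\cup B'}(p)$. Apply this to the blocks of a control one at a time.
\end{proof}

For the upper bound, fix an integer $r=r(\alpha)\ge1$ with $\alpha^{1/r}\le2^{1/4}$, and set
\[
 \tau^j_i(q)=\|X^j_i\|_{\max\{q,2\}}^{1/r},\qquad q\ge0.
\]
This function is nondecreasing, equals $1$ on $[0,2]$, and satisfies $\tau^j_i(2q)\le2^{1/4}\tau^j_i(q)$.

\begin{lemma}\label{lem:product}
Let $X=X^j_i$ and $\tau=\tau^j_i$. There is a nonnegative sequence $b=b^j_i\in\ell_2$ with the following properties.
\begin{enumerate}[(a)]
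\item $|b|\le2$, and $\rho_q(b)\le4\min\{\sqrt q,\tau(q)\}$ for all $q\ge0$.
\item If $\tilde X$ is a product of $r$ independent copies of $\sum_kb_k\e_k$, then
\[
 \Pro(|X|>t)\le16^r\,\Pro(4^r\alpha|\tilde X|>t)\quad\text{for all }t>0.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau_0=0$ and $\tau_m=\tau(2^m)$ for $m\ge1$. Let $b$ consist of consecutive groups of coordinates. Group $m\ge1$ has $2^m$ coordinates, each equal to $2^{-m}(\tau_m-\tau_{m-1})$. The first $m$ groups have sum $\tau_m$. The remaining coordinates have sum of squares at most
\[
 \sum_{l>m}2^{-l}\tau_l^2\le2^{-m}\tau_m^2\sum_{k\ge1}2^{-k/2}\le4\cdot2^{-m}\tau_m^2.
\]
With $m=1$ this gives $|b|^2\le\frac12+2$, so $|b|\le2$ and $\rho_q(b)\le2\sqrt q$. By \eqref{eq:rho} it also gives $\rho_{2^m}(b)\le3\tau_m$. If $m\ge1$ is the least integer with $q\le2^m$, then $\tau_m\le2^{1/4}\tau(q)$. Since $3\cdot2^{1/4}<4$, (a) follows.

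The first $m$ groups contain $2^{m+1}-2$ coordinates. If all their signs are positive and the rest of the sum is nonnegative, then $\sum_kb_k\e_k\ge\tau_m$. Consequently,
\begin{equation}\label{eq:tail-tilde}
 \Pro\big(|\tilde X|\ge\|X\|_{2^m}\big)\ge4^{-r2^m}\ge\Pro\big(|X|>4^r\|X\|_{2^m}\big),
\end{equation}
where the second step is Markov's inequality.

If $t<4^r$, the first inequality with $m=1$ shows that the right side of (b) is at least one. If $t\ge4^r\|X\|_{2^m}$ for all $m$, the left side of (b) vanishes. In the remaining case there is $m\ge1$ with
\[
 4^r\|X\|_{2^m}\le t<4^r\|X\|_{2^{m+1}}\le4^r\alpha\|X\|_{2^m},
\]
and (b) follows from \eqref{eq:tail-tilde}.
\end{proof}

Substituting $\tilde X$ for $X$ produces a chaos in random signs in which every index is repeated $r$ times. Its controls give rise to arrays with overlapping index sets.

\begin{definition}\label{def:system}
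A \emph{factor} is a triple $(F,B,s)$ with $s\in B\subset[d]$ and $F\in\cH_B$, for which there are $q_i\ge0$ with $\sum_iq_i\le p$ and
\begin{equation}\label{eq:factor}
 |F_{s:i}|\le\min\{\sqrt{q_i},\tau^s_i(q_i)\}\quad\text{for all }i\in[n].
\end{equation}
We call $s$ its root. The factor is \emph{small} if $|F_{s:i}|\le1$ for all $i$.

A \emph{system} is a finite family of factors whose sets $B$ cover $[d]$, such that each $s\in[d]$ is the root of at most $r$ factors that are not small. Its \emph{weight} is the sum of $2|B|-1$ over its factors. Given $M\in\cH_{[d]}$, its \emph{value} is $\sum_\bi M(\bi)\prod F(\bi_B)$, where the product runs over its factors.
\end{definition}

\begin{lemma}\label{lem:system}
The norm $\|\ip M{X^{[d]}}\|_p$ is at most $C$ times the supremum of the values of systems of weight at most $2rd$.
\end{lemma}

\begin{proof}
Let $\e^{j,l}_{i,k}$ be independent signs and set
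\[
 \tilde X^j_i=\prod_{l=1}^r\sum_kb^j_{i,k}\e^{j,l}_{i,k}.
\]
Apply Lemma \ref{lem:product}(b) and (A2) to one vector at a time. This gives $\|\ip M{X^{[d]}}\|_p\le C\|\ip M{\tilde X^{[d]}}\|_p$. The sums over $k$ converge in $L_p$, and truncating them preserves Lemma \ref{lem:product}(a). We may therefore assume that they are finite.

Now $\ip M{\tilde X^{[d]}}$ is a chaos of order $rd$ in the sign vectors $\e^{j,l}$, $(j,l)\in[d]\times[r]$. Its coefficient at $(i_{j,l},k_{j,l})_{j,l}$ vanishes unless $i_{j,l}=i_j$ is independent of $l$ for every $j$. In that case the coefficient is $M(\bi)\prod_{j,l}b^j_{i_j,k_{j,l}}$. Apply Lemma \ref{lem:signs} to this chaos.

Consider a rooted partition of $[d]\times[r]$, with arrays $T^G$ on its blocks $G$ satisfying \eqref{eq:signcontrol}. Let $B(G)\subset[d]$ be the projection of $G$, and define
\[
 F^G(\bi_{B(G)})=\sum_{(k_{j,l})_{(j,l)\in G}}T^G\big((i_j,k_{j,l})_{(j,l)\in G}\big)\prod_{(j,l)\in G}b^j_{i_j,k_{j,l}}.
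\]
The pairing in Lemma \ref{lem:signs} equals $\sum_\bi M(\bi)\prod_GF^G(\bi_{B(G)})$.

Let $(s,l)$ be the root of $G$. Let $u_{i,k}$ be the norm of the slice of $T^G$ in which the root index equals $(i,k)$, and put $q_i=\sum_ku_{i,k}^2$. Then $u_{i,k}\le1$ and $\sum_iq_i\le p$. Use the triangle inequality in $k_{s,l}$ and the Cauchy--Schwarz inequality in the other $|G|-1$ summation variables. Together with Lemma \ref{lem:product}(a), this gives
\[
 |F^G_{s:i}|\le2^{|G|-1}\sum_kb^s_{i,k}u_{i,k}\le2^{|G|-1}\rho_{q_i}(b^s_i)\le2^{|G|+1}\min\{\sqrt{q_i},\tau^s_i(q_i)\}.
\]
Thus $(2^{-|G|-1}F^G,B(G),s)$ is a factor. The sets $B(G)$ cover $[d]$, at most $r$ blocks have their root in $\{s\}\times[r]$, and $\sum_G|B(G)|\le rd$. These factors therefore form a system of weight at most $2rd$. The pairing is at most $4^{rd}$ times the absolute value of the value of this system, and the sign of a value can be changed by changing the sign of one factor.
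\end{proof}

\begin{lemma}\label{lem:overlap}
The value of a system of weight at most $2rd$ is at most $C\sup_{T\in\cC_{[d]}(p)}\ip MT$.
\end{lemma}

\begin{proof}
Call a system \emph{reduced} if any $j\in[d]$ that belongs to the sets of two different factors is the root of both.

\textbf{Removing an overlap.} Suppose that a system is not reduced. It then has two factors $(F,B,s)$ and $(F',B',s')$ and an element $j\in B\cap B'$ with $j\ne s'$. Let
\[
 U=\{u\in[n]:|F'_{j:u}|>1\}.
\]
By \eqref{eq:factor}, $|U|\le|F'|^2\le p$. Split the value of the system into the part with $i_j\notin U$ and the part with $i_j\in U$.

For the first part, replace the two factors by
\[
 F''(\bi_{B\cup B'})=F(\bi_B)F'(\bi_{B'})\mathbf 1_{\{i_j\notin U\}},
\]
with root $s$. For fixed $\bi_B$ with $i_j\notin U$, the sum of $F'(\bi_{B'})^2$ over $\bi_{B'\setminus B}$ is at most $|F'_{j:i_j}|^2\le1$. Hence $|F''_{s:i}|\le|F_{s:i}|$ for all $i$. So $(F'',B\cup B',s)$ is a factor, and it is small if $(F,B,s)$ is small. We obtain a system whose weight has dropped by at least one.

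For the second part, we may assume $U\ne\emptyset$. Let $\theta=(\theta_u)_{u\in U}$ be independent signs and let $H=\cH_{B'\setminus\{j,s'\}}$. For each $i$, let $h_{i,u}\in H$ be the slice of $F'$ with $i_{s'}=i$ and $i_j=u$. For vectors $w_u\in H$, the fourth moment bound $\E|\sum\theta_uw_u|^4\le3(\sum|w_u|^2)^2$ and H\"older's inequality imply
\[
 \Big(\sum_u|w_u|^2\Big)^{1/2}\le\sqrt3\,\E\Big|\sum_u\theta_uw_u\Big|.
\]
The linear functional $\sum_u\theta_uw_u\mapsto\sum_u\ip{h_{i,u}}{w_u}$ therefore has norm at most $\sqrt3\,|F'_{s':i}|$ on a subspace of $L_1(\{-1,1\}^U;H)$. By the Hahn--Banach theorem, there is a function $\psi_i:\{-1,1\}^U\to H$ such that
\[
 \max_\theta|\psi_i(\theta)|\le|F'_{s':i}|,\qquad h_{i,u}=\sqrt3\,\E[\theta_u\psi_i(\theta)]\quad\text{for all }u\in U.
\]
Let $F^\theta\in\cH_{B'\setminus\{j\}}$ have slices $F^\theta_{s':i}=\psi_i(\theta)$. Extend $\theta$ by zero to a vector in $\R^n$. Then
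\[
 F'(\bi_{B'})\mathbf 1_{\{i_j\in U\}}=\sqrt3\,\E\big[F^\theta(\bi_{B'\setminus\{j\}})\,\theta_{i_j}\big].
\]
For every $\theta$, the triple $(F^\theta,B'\setminus\{j\},s')$ is a factor, and it is small if $(F',B',s')$ is small. The triple $(\theta,\{j\},j)$ is a small factor, with $q_i=\mathbf 1_{\{i\in U\}}$. Replacing $(F',B',s')$ by these two factors gives a system whose weight has dropped by one.

The original value is thus the value of one system of smaller weight, plus $\sqrt3$ times an average of such values. After at most $2rd$ steps, it is bounded by $(1+\sqrt3)^{2rd}$ times the supremum of the values of reduced systems of weight at most $2rd$.

\textbf{Reduced systems.} In a reduced system, group the factors according to their roots. Let $B_s$ be the union of the sets of the factors with root $s$, and let $T^s\in\cH_{B_s}$ be the product of these factors. The sets $B_s$ form a rooted partition of $[d]$. Within a group, two sets meet only in $s$. Hence $|T^s_{s:i}|$ is the product of the slice norms $|F_{s:i}|$ over the group.

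Let $Q_i$ be the sum over the group of the numbers $q_i$ from \eqref{eq:factor}. There are at most $2rd$ factors, so $\sum_iQ_i\le2rdp$. If $Q_i\le2$, every slice norm is at most $\min\{\sqrt{Q_i},1\}$, and so is their product. If $Q_i>2$, at most $r$ slice norms exceed one, and their product is at most $\tau^s_i(Q_i)^r=\|X^s_i\|_{Q_i}$. In both cases $|T^s_{s:i}|\le t^s_i(Q_i)$.

Therefore $\bigotimes_sT^s\in\cC_{[d]}(2rdp)$. By Lemma \ref{lem:K}(i), this set is contained in $C\,\cC_{[d]}(p)$.
\end{proof}

Lemma \ref{lem:lower} gives the lower bound of Theorem \ref{thm:real}. Lemmas \ref{lem:system} and \ref{lem:overlap} give the upper bound.

\section{Proof of Theorem \ref{thm:main}}\label{S:main}

We first check that Assumption \ref{as:reg} implies Assumption \ref{as:ws} with $\beta=\beta(\alpha)$. Part (a) is (A4). Part (b) follows from Theorem \ref{thm:real} with $d=1$ and Lemma \ref{lem:K}(i).

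Let $N(T)=\|A(T)\|$. Theorem \ref{thm:reduction} gives $\|S\|_p\asymp\max_J\sigma_J(N,p)$. For $J=\emptyset$ we have $\sigma_J(N,p)=\E\|S\|$, which is the corresponding term of $\Lambda(p)$. For $J\ne\emptyset$, apply Theorem \ref{thm:real} to the vectors $(X^j)_{j\in J}$. By \eqref{eq:sigma},
\[
 \sigma_J(N,p)=\sup_{M\in L(N_J)}\|\ip M{X^J}\|_p\asymp\sup_{M\in L(N_J)}\ \sup_{T\in\cC_J(p)}\ip MT=\sup_{T\in\cC_J(p)}N_J(T).
\]
This proves \eqref{eq:main}.

The first bound in \eqref{eq:tails} follows from Markov's inequality. For the second, Lemma \ref{lem:double} and the Paley--Zygmund inequality give $C_1=C_1(d,\alpha)\ge1$ such that
\[
 \Pro\big(\|S\|\ge\tfrac12\|S\|_q\big)\ge e^{-C_1q}\quad\text{for all }q\ge2.
\]
Take $q=\max\{2,p/C_1\}$. The right side is then $\min\{e^{-2C_1},e^{-p}\}$. Since $p\le C_1q$, Lemma \ref{lem:double} and \eqref{eq:main} give $\Lambda(p)\le C\|S\|_q$. This proves \eqref{eq:tails}. \qed

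\appendix
\section{Some properties of sums of independent variables}\label{S:appendix}

We use the following published results. In (A1) and (A2), the $v_i$ are finitely many vectors in a Banach space and $p\ge1$.

\begin{enumerate}
\item[(A1)] \emph{Symmetrization} \cite[Lemma 6.3]{lt}. Let the $\xi_i$ be independent and centered, and let the $\e_i$ be independent signs, independent of $\xi$. Then
\[
 \tfrac12\Big\|\sum v_i\e_i\xi_i\Big\|_p\le\Big\|\sum v_i\xi_i\Big\|_p\le2\Big\|\sum v_i\e_i\xi_i\Big\|_p.
\]
\item[(A2)] \emph{Comparison of tails} \cite[Lemma 4.6]{lt}. Let $(\xi_i)$ and $(\eta_i)$ be sequences of independent symmetric variables, and let $\kappa\ge1$. If $\Pro(|\xi_i|>t)\le\kappa\Pro(|\eta_i|>t)$ for all $i$ and $t>0$, then $\|\sum v_i\xi_i\|_p\le\kappa\|\sum v_i\eta_i\|_p$. The case $\kappa=1$ contains the contraction principle.
\item[(A3)] \emph{Sums of signs} \cite{ms,hi}. There is a universal $c>0$ such that $c\rho_p(v)\le\|\ip v\e\|_p\le\rho_p(v)$ for all $v\in\R^n$ and $p\ge2$. The upper bound is Khintchine's inequality combined with \eqref{eq:rho}.
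\item[(A4)] \emph{Weak and strong moments} \cite[Theorem 1.1]{ls}. Let $X$ have independent centered coordinates with finite moments and $\|X_i\|_{2q}\le\alpha\|X_i\|_q$ for all $q\ge2$. Then $X$ satisfies the inequality of Assumption \ref{as:ws}(a), with $\beta$ depending only on $\alpha$.
\end{enumerate}

\begin{lemma}\label{lem:K}
Under Assumption \ref{as:reg}, the following hold for $p\ge2$.
\begin{enumerate}[(i)]
\item $K_j(2p)\subset2\alpha K_j(p)$.
\item If the variables are symmetric, then $\ip vx\le C(\alpha)\|\ip v{X^j}\|_p$ for all $v\in\R^n$ and $x\in K_j(p)$.
\item $|M|\le C(d,\alpha)\,\E|\ip M{X^J}|$ for all $J\subset[d]$ and $M\in\cH_J$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We have $t^j_i(2q)\le\sqrt2\,t^j_i(q)$ for $q\le1$ and $t^j_i(2q)\le\alpha t^j_i(q)$ for $q\ge1$. Replace each $q_i$ in Definition \ref{def:K} by $q_i/2$.

(iii) For vectors $h_i$ in a Euclidean space, expanding the fourth power gives $\E|\sum_ih_iX^j_i|^4\le3\alpha^4(\sum_i|h_i|^2)^2$. Applying this once for each $j\in J$ gives $\E\ip M{X^J}^4\le(3\alpha^4)^{|J|}|M|^4$. Since $\E\ip M{X^J}^2=|M|^2$, the claim follows from H\"older's inequality.

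(ii) Let $(q_i)$ be as in Definition \ref{def:K}, and let $I=\{i:q_i>2\}$. H\"older's inequality gives $\E|X^j_i|\ge\alpha^{-2}$. By (A3), the contraction principle and Jensen's inequality,
\[
 \sum_{i\notin I}v_ix_i\le\rho_p(v)\le c^{-1}\|\ip v\e\|_p\le c^{-1}\alpha^2\|\ip v{X^j}\|_p.
\]
For $i\in I$, symmetry and the Paley--Zygmund inequality show that the event $v_iX^j_i\ge\frac12|v_i|\|X^j_i\|_{q_i}$ has probability at least
\[
 \tfrac12(1-2^{-q_i})^2\alpha^{-2q_i}\ge(2\alpha^2)^{-q_i}.
\]
These events occur together with probability at least $(2\alpha^2)^{-p}$. Consequently,
\[
 \sum_{i\in I}v_ix_i\le4\alpha^2\Big\|\sum_{i\in I}v_iX^j_i\Big\|_p\le4\alpha^2\|\ip v{X^j}\|_p.\qedhere
\]
\end{proof}

\end{document}
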